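# Uniform regularity and relaxation for the non-cutoff Boltzmann equation without a no-vacuum hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Imbert and Silvestre proved that periodic solutions of the non-cutoff Boltzmann equation are smooth uniformly in time and converge to equilibrium, provided the mass, energy and entropy densities are bounded above and the mass density is bounded below. For $0<\gamma+2s\le2$, we show that the upper bounds on mass and energy suffice. The main step is a Gaussian lower bound whose constants depend only on macroscopic quantities. It holds for all $\gamma>-d$, on the torus and in every bounded connected $C^1$ domain with the usual boundary conditions. The proof combines Briant's vacuum-filling mechanism with a De Giorgi iteration that generates its own ellipticity.

## 1. Introduction

We study, in dimension $d\ge2$,

$$\mathcal Tf:=\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad Q(f,g)=\iint(f'_*g'-f_*g)\,|v-v_*|^\gamma b(\cos\theta)\,d\sigma\,dv_*.$$

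Here $b\approx\sin(\theta/2)^{-(d-1)-2s}$, $\gamma>-d$ and $0<s<1$. All constants may depend on $d$ and on the collision kernel. We write $y=(t,x)$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. Balls in $\mathbb R^{1+d}$ are denoted $\mathbb B_r$, and balls in $\mathbb R^d$ are denoted $B_r$.

### 1.1 The problem and previous results

Let $0\le\gamma+2s\le2$, and suppose that at every $(t,x)$

$$0<c\le\int f\,dv\le C,\qquad \int|v|^2f\,dv\le C,\qquad\int f\log f\,dv\le C.\tag{1.1}$$

On the torus, Imbert and Silvestre [IS1] then obtain $C^\infty$ estimates that are uniform in time. With the Gaussian lower bound of Imbert, Mouhot and Silvestre [IMS] and the theorem of Desvillettes and Villani [DV], this gives convergence to equilibrium. They ask whether (1.1) can be weakened [IS1, §1.2.3]. The closest results are these.

* Henderson, Snelson and Tarfulea [HST] remove the lower mass bound and the entropy bound on **finite** time intervals. Their constants depend on the length of the interval and on a ball on which the initial datum is bounded below. This gives a continuation criterion, but no control as $t\to\infty$.
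* Fernández-Real, Ros-Oton and Weidner [FRW] replace the entropy bound by pressure and moment bounds, for hard potentials. They still assume nondegeneracy at every $(t,x)$.
* For **cutoff** hard potentials on the torus, He, Jiang, Kim, Lee and Park [HJKLP] obtain a time-uniform lower bound on the density. They assume a weighted $L^1_vL^\infty_x$ bound, which is stronger than a bound on the densities. Their constants depend on the solution.
* In bounded domains, lower bounds are due to Briant [B1, B2] in the convex case and to Su [Su] without convexity. Without cutoff these bounds are weaker than Gaussian. Briant's have the form $ce^{-C|v|^K}$ with $K>2$, and use a $W^{2,\infty}_v$ bound and the modulus of continuity of $f$.

To my knowledge, two questions have remained open. The first is whether upper bounds on mass and energy alone imply uniform regularity and relaxation. The second is whether a Gaussian lower bound holds up to a physical boundary without cutoff. We answer both.

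### 1.2 Results

A *Schwartz solution* is a smooth solution $f\ge0$ on $[0,T)\times\mathbb T^d\times\mathbb R^d$ that decays rapidly in $v$ together with all its derivatives, locally uniformly in $t$. We allow $T=\infty$.

**Theorem 1.** *Let $0<\gamma+2s\le2$ and $0<\tau<T$. Let $f$ be a Schwartz solution with*

$$\sup_{t,x}\int(1+|v|^2)f\,dv\le\Lambda,\qquad \iint f(0)\ge M_0>0,\qquad\iint f(0)\log f(0)\le H_0.$$

*(a) There is $a>0$, depending only on $\tau,\Lambda,M_0,H_0$, such that $ae^{-|v|^2/a}\le f\le1/a$ for $\tau\le t<T$. In particular (1.1) holds on $[\tau,T)$.*

*(b) Every weighted derivative $\langle v\rangle^jD^kf$ is bounded on $[\tau,T)$, independently of $T$. If $\gamma>0$, the bound depends only on $j,k,\tau,\Lambda,M_0,H_0$. If $\gamma\le0$, it also depends on the numbers $\sup_{x,v}\langle v\rangle^rf(\tau/2)$, $r\ge0$.*

*(c) If $T=\infty$, then $f(t)$ converges to the Maxwellian $\mathcal M$ with the same mass, momentum and energy. The convergence is faster than any power of $t$, in every polynomially weighted $C^k$ norm.*

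The lower bound holds much more generally. Let $\Omega$ be $\mathbb T^d$ or a bounded connected $C^1$ domain with outer normal $n$. A *classical solution* is a pointwise solution $f\ge0$ in $(0,T)\times\Omega\times\mathbb R^d$ such that:

* $f$ is $C^1$ and $D_v^2f$ is continuous;
* $f(y,\cdot)\in L^1\cap L^\infty$ for each $y$;
* $f$ extends continuously to the boundary points with $v\cdot n\neq0$.

These properties are used only qualitatively. With $\kappa=(\gamma+2s)_+$, the quantitative hypotheses are

$$\int f(y,w)|v-w|^{\gamma+2s}dw\le\Lambda\langle v\rangle^\kappa\quad\text{for all }y,v,\tag{H}$$

$$\iint f(t)\ge M_0>0,\qquad\iint f(t)\big(|v|^2+\log_+f(t)\big)\le H_0\quad\text{for all }t.\tag{G}$$

If $0\le\gamma+2s\le2$, (H) follows from bounds on the mass and energy densities. If $\gamma+2s<0$, it follows from a bound in $L^1_v\cap L^p_v$ with $p>d/(d+\gamma+2s)$. Condition (G) involves only total mass, energy and entropy.

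At the boundary we assume, for $v\cdot n(x)<0$,

$$f(t,x,v)\ge(1-\iota)f(t,x,\mathcal Rv)+\iota\,b_0e^{-|v|^2/b_0}\min\{1,J(t,x)\}.\tag{BC}$$

Here $J=\int_{w\cdot n>0}f\,w\cdot n\,dw$, $\iota=\iota(t,x)\in[0,1]$, $b_0\in(0,1]$, and $\mathcal R$ is specular reflection or $v\mapsto-v$. This covers specular, bounce-back, diffuse and Maxwell reflection, with wall temperature bounded above and below. It also covers inflow data bounded below by a Gaussian.

**Theorem 2.** *Let $\gamma>-d$ and $0<\tau<T$. Every classical solution satisfying (H), (G) and (BC) obeys*

$$f(t,x,v)\ge ae^{-|v|^2/a}\quad\text{on }[\tau,T)\times\Omega\times\mathbb R^d,$$

*where $a>0$ depends only on $\tau,\Omega,\Lambda,M_0,H_0,b_0$.*

Maxwellians show that the exponent $2$ is optimal. Maxwellians of small density or small temperature show that the dependence on $M_0$ and $H_0$ is necessary.

Since the constants do not depend on the history of the solution, bounds along a sequence of time windows already force relaxation.

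**Corollary 3.** *Let $\gamma>0$ and $\gamma+2s\le2$, and let $f\not\equiv0$ be a global Schwartz solution. Then either $f(t)\to\mathcal M$ in $L^1$, or for every $\delta>0$*

$$\sup_{[t,t+\delta]\times\mathbb T^d}\int(1+|v|^2)f\,dv\longrightarrow\infty\quad\text{as }t\to\infty.$$

All these results remain conditional on upper bounds, which we do not prove. At the endpoint $\gamma+2s=0$, Theorem 2 removes the lower mass bound from (1.1), but we do not remove the entropy bound.

### 1.3 Method

We use the mechanism of Briant [B1]. One starts from a small phase-space ball on which $f$ is bounded below. Collisions there create arbitrarily fast particles, which reach the whole domain almost at once. One then passes to lower bounds depending only on $|v|$, which reflections preserve.

In [B1] the initial ball comes from continuity, and in [HST] it is assumed. Neither controls its size when the argument is restarted at a late time. Our main new estimate does.

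**Theorem 4.** *Let $0<r_0\le1$, $R\ge2$ and $\ell,\mu>0$. Let $f$ be a classical solution satisfying (H) for $y\in\mathbb B_{4r_0}$. Suppose*

$$|\{f\ge\ell\}\cap(\mathbb B_{r_0}\times B_R)|\ge\mu.$$

*Then $f\ge\ell/4$ on $\mathbb B_r(y_0)\times B_r(v_0)$ for some $y_0\in\mathbb B_{r_0}$ and $v_0\in B_R$, where $r>0$ depends only on $r_0,R,\ell,\mu,\Lambda$.*

The weak Harnack inequality of [IS2] does not apply here, because ellipticity is known only on a measurable set of points $(t,x)$. We exploit the fact that a kinetic cylinder of radius $\rho$ has width $\rho^{1+2s}$, much less than its length $\rho^{2s}$. Lower bounds on such cylinders control the density averaged over the width. By velocity averaging, the near-vacuum set then occupies only a fraction $\rho^{c}$ of a ball of radius $\rho^{2s}$. This is enough ellipticity to pass from $\rho$ to $\rho/2$.

We also avoid any analysis of grazing trajectories. Outgoing particles alone give a positive gain term at every velocity.

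## 2. Preliminaries

### 2.1 The collision operator

We use the Carleman representation and the cancellation lemma [ADVW], in the form of [Si, §§4–5]. After the usual modification of $b$, which leaves $Q(f,f)$ unchanged,

$$Q(f,g)=Lg+\lambda g,\qquad Lg(v)=\mathrm{p.v.}\int(g(v')-g(v))K(v,v')\,dv'.\tag{2.1}$$

Here $\lambda=C_b\,f*|\cdot|^\gamma\ge0$ and

$$K(v,v+z)=K(v,v-z)\approx|z|^{-d-2s}\int_{w\perp z}f(v+w)|w|^{\gamma+2s+1}dw.\tag{2.2}$$

These objects depend on $y$. In particular $\mathcal Tf\ge Lf$. The identity

$$\int_{\mathbb S^{d-1}}\int_{w\perp e}F(w)\,dw\,de=|\mathbb S^{d-2}|\int\frac{F(w)}{|w|}\,dw\tag{2.3}$$

and (H) give

$$\int\min\{1,|z|^2/r^2\}K(v,v+z)\,dz\le C\Lambda\langle v\rangle^\kappa r^{-2s}\qquad(r>0).\tag{2.4}$$

Since $K$ is even in $z$, it follows that $|L\varphi(v)|\le C\Lambda\langle v\rangle^\kappa\|\varphi\|_{C^2}$. Conservation of mass for $Q(f,\cdot)$ reads

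$$\int(Lg+\lambda g)\,dv=0\qquad(g\in C_c^{1,1}).\tag{2.5}$$

To justify (2.5) at this regularity, take $g\ge0$ and truncate $b$ to $\theta>\varepsilon$. The truncated identity follows from the pre-post collisional change of variables. As $\varepsilon\to0$, the convergence is dominated on bounded sets and monotone away from $\operatorname{supp}g$. A general $g$ is a difference of nonnegative ones.

An operator $L$ of the form (2.1) is *admissible on $B_R$ with constant $A$* if:

* $K(v,v+z)$ is nonnegative and even in $z$;
* $\int\min\{1,|z|^2\}K(v,v+z)\,dz\le A$ for $v\in B_R$;
* (2.5) holds for some $0\le\lambda\in L^1_{\rm loc}$.

Set

$$\Gamma(g,h)(v)=\int(g(v')-g(v))(h(v')-h(v))K(v,v')\,dv',\qquad D(g)=\int\Gamma(g,g)\,dv.$$

Then $L(gh)=gLh+hLg+\Gamma(g,h)$.

### 2.2 A truncation inequality

Suppose $g\ge0$ has the interior regularity of a classical solution and $\mathcal Tg\ge Lg$. Let $\psi$ be smooth, bounded with its derivatives, and nonpositive for large $|v|$. Put

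$$u=(\psi-g)_+,\qquad U=u^2,\qquad S(v)=\int(g-\psi)_+(v')K(v,v')\,dv'.$$

Then $U$ is $C^1$, $U(y,\cdot)\in C_c^{1,1}$, and

$$\mathcal TU+\Gamma(u,u)\le LU+2u(\mathcal T\psi-L\psi-S),\tag{2.6}$$

where the last term is read as $0$ if $u=0$.

Indeed, where $u>0$ we have $L(\psi-g)=Lu-S$ and $2uLu=LU-\Gamma(u,u)$. Where $u=0$ we have $\mathcal TU=0$ and $LU=\Gamma(u,u)$. Note also that $\int LU\,dv\le0$, by (2.5).

### 2.3 Coercivity

We use the following theorem of Chaker and Silvestre [CS, Theorem 1.3], as restated in [IS1, §2.2]. Suppose that for each ball $B\subset B_2$ and each $v\in B$, the inequality $K(v,v')\ge c|v-v'|^{-d-2s}$ holds for $v'$ in a subset of $B$ of measure at least $c|B|$. Then $[g]^2_{H^s(B_1)}\le CD(g)$ for all $g$, where $[\,\cdot\,]$ is the Gagliardo seminorm.

**Lemma 5.** *If $|\{w\in B_{3R}:f(y,w)\ge\ell'\}|\ge\mu'>0$ with $\ell'>0$, then $[g]^2_{H^s(B_{2R})}\le C(R,\ell',\mu')D_y(g)$ for all $g$.*

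*Proof.* We use the cone argument of [Si]. Fix $v\in B_{4R}$. Remove from the given set a ball about $v$ of measure $\mu'/2$, and call the remainder $\mathcal A$.

The area of $\mathcal A\cap(v+e^\perp)$ is bounded above. By (2.3), its integral over $e\in\mathbb S^{d-1}$ is bounded below. So this area is at least $c$ on a symmetric set of directions of measure at least $c$. By (2.2), $K(v,v+z)\ge c|z|^{-d-2s}$ for $z$ in these directions.

Let $B\ni v$ be a ball of radius $r$, and let $e_0$ be a unit vector along a line through $v$ and its centre. The chord through $v$ in direction $e$ has length at least $2r|e\cdot e_0|$. After discarding a thin band of directions around $e_0^\perp$, we see that the cone fills a fixed fraction of $B$. Apply the quoted theorem after a dilation. ∎

## 3. Energy and averaging estimates without ellipticity

Fix $q=d+3$ and $\alpha=1/(4q+8)$. The second estimate below is a velocity averaging lemma in the manner of [GLPS, DLM]. We need its precise dependence on the measure of the support.

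**Lemma 6.** *Let $O\subset\mathbb R^{1+d}$ be open. For $y\in O$, let $L_y$ be admissible on $B_{2R}$ with constant $A$, and let $g$ be as in §2.2. Let $\psi\in C_c^\infty(O\times B_R)$ with $0\le\psi\le1$, and put $a=|\{g<\psi\}|$. Then*

$$\sup_t\iint U\,dx\,dv+\int D_y(u)\,dy\le Ca,\tag{3.1}$$

$$\Big\|\int U\varphi\,dv\Big\|_{H^\alpha(\mathbb R^{1+d})}\le Ca^{1/2}\|\varphi\|_{C^q}\quad\text{for all }\varphi=\varphi(v).\tag{3.2}$$

*The constant depends only on $R$, $A$ and $\|\psi\|_{C^2}$.*

*Proof.* The last term of (2.6) is at most $C\mathbf 1_{u>0}$. Integration gives (3.1).

Put $H=LU+\lambda U$ and $h=\mathcal TU-H$. By (2.6), $h\le C\mathbf 1_{u>0}$. By (2.5), $\int h\,dv=\int\mathcal TU\,dv$, whose integral in $y$ is zero. Hence $\|h\|_{L^1}\le Ca$.

For $\phi\in C_c^2(B_{2R})$, apply (2.5) to $U\phi$ and to $\phi^2$. This gives

$$\int H\phi\,dv=-\int UL\phi\,dv-\int\Gamma(U,\phi)\,dv,\qquad D(\phi)\le-2\int\phi L\phi\,dv\le C\|\phi\|_{C^2}^2.$$

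Also $D(U)\le4D(u)$. Cauchy–Schwarz, (3.1) and the embedding $H^q\subset C^2$ yield

$$\|H\|^2_{L^2_yH^{-q}_v(B_{2R})}\le Ca.$$

We may assume that $\varphi$ is supported in $B_{2R}$ and $\|\varphi\|_{C^q}=1$. Let $F=\int U\varphi\,dv$. Then $\|F\|_2^2\le Ca$ and $\|F\|_\infty\le C$. Let $F_N$ be the Littlewood–Paley piece of $F$ at frequencies $|(\omega,\xi)|\approx N\ge1$, where $(\omega,\xi)$ is dual to $(t,x)$.

Take $\vartheta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $0<\delta\le1$, put $z=(\omega+v\cdot\xi)/(\delta N)$. Since $\mathcal TU=H+h$,

$$\widehat U=\vartheta(z)\widehat U+\frac1{\delta N}\,\frac{1-\vartheta(z)}{iz}\,(\widehat H+\widehat h).$$

This splits $F_N$ into three terms.

* The set $\{v\in B_{2R}:|z|\le2\}$ has measure at most $C\delta$. So the first term has squared $L^2$ norm at most $C\delta a$.
* The function $\varphi(v)(1-\vartheta(z))/z$ has $H^q_v$ norm at most $C\delta^{-q}$. So the second term has squared $L^2$ norm at most $CN^{-2}\delta^{-2q-2}a$.
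* For fixed $v$, localize the multiplier $(1-\vartheta(z))/z$ to frequency $N$ and rescale to frequency $1$. Its $H^q$ norm is at most $C\delta^{-q}$. As $q>(d+1)/2$, its kernel has $L^1$ norm at most $C\delta^{-q}$. So the third term has $L^1$ norm at most $CN^{-1}\delta^{-q-1}a$.

Whenever $F_N=F'+F''$, we have $\|F_N\|_2^2\le\|F'\|_2^2+2\|F_N\|_\infty\|F''\|_1$. Choosing $\delta=N^{-1/(q+2)}$ gives $\|F_N\|_2^2\le CaN^{-4\alpha}$. Summing over dyadic $N$ proves (3.2). ∎

## 4. Proof of Theorem 4

In this section constants depend only on $r_0,R,\ell,\mu,\Lambda$. Put $g=f/\ell$, so that $\mathcal Tg\ge Lg$. Write $\operatorname{dens}(E\mid F)=|E\cap F|/|F|$. For $y=(t,x)$ define the tube and the cylinder

$$Z_\rho(y,v)=\{(t',x'):|t'-t|<\rho^{2s},\ |x'-x-(t'-t)v|<\rho^{1+2s}\},$$

$$\mathcal C_\rho(y,v)=Z_\rho(y,v)\times B_\rho(v).$$

If $|v|\le R$ and $\rho\le1$, then $Z_\rho(y,v)\subset\mathbb B_{(R+2)\rho^{2s}}(y)$.

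### Step 1. The elliptic set

For $y\in\mathbb B_{r_0}$ let $E_y=\{v\in B_R:g(y,v)\ge1\}$. Put

$$\mu_1=\frac{\mu}{2|\mathbb B_{r_0}|},\qquad Y=\{y\in\mathbb B_{r_0}:|E_y|\ge\mu_1\}.$$

Then $|Y|\ge\mu/(2|B_R|)$.

Let $\Phi(z)=1-(1-z)_+^2$. Take $\chi\in C_c^\infty(B_{3R})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{2R}$. Define

$$m(y)=\int\Phi(g)\chi\,dv,\qquad m_0=\mu_1/64,\qquad G=\{y\in\mathbb B_{4r_0}:m(y)>m_0\}.$$

The function $m$ is continuous, and $m\ge\mu_1$ on $Y$. Since $\Phi(g)\le\min\{2g,1\}$, for $y\in G$ we have $g\ge m_0/(4|B_{3R}|)$ on a subset of $B_{3R}$ of measure at least $m_0/2$. By Lemma 5,

$$[\phi]^2_{H^s(B_{2R})}\le CD_y(\phi)\quad\text{for all }y\in G\text{ and all }\phi.\tag{4.1}$$

Next, whenever $r\le r_0$, $\mathbb B_{3r}(y)\subset\mathbb B_{4r_0}$ and $|h|\le r$,

$$\frac1{|\mathbb B_r|}\int_{\mathbb B_r(y)}|m(y'+h)-m(y')|^2dy'\le C(|h|/r)^{2\alpha}.\tag{4.2}$$

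To see this, dilate $\mathbb B_r(y)$ to $\mathbb B_1$, leaving $v$ unchanged. The operator becomes $rL$, which is uniformly admissible. Apply (3.2) with $\varphi=\chi$ and a fixed $\psi\in C_c^\infty(\mathbb B_3\times B_{4R})$ equal to $1$ on $\mathbb B_2\times B_{3R}$. On $\mathbb B_2$ we have $m=\int\chi-\int U\chi$, and (4.2) follows.

### Step 2. Halving the scale

The next lemma is a De Giorgi step in the style of [GIMV, IS2], with an error term for the non-elliptic set.

**Lemma 7.** *There are $p>2$ and $\beta>0$ with the following property. Let $v\in B_{R+1}$, $\rho\le1$, $y=(t,x)$, $Z_\rho(y,v)\subset\mathbb B_{4r_0}$ and $0<\varepsilon<l\le1$. Put $a=\operatorname{dens}(\{g<l\}\mid\mathcal C_\rho(y,v))$. Then*

$$\operatorname{dens}(\{g<l-\varepsilon\}\mid\mathcal C_{\rho/2}(y,v))\le\operatorname{dens}(G^c\mid Z_{\rho/2}(y,v))+C\varepsilon^{-2p}a^{1+\beta},\tag{4.3}$$

$$\operatorname{dens}\big(\{g(t,\cdot,\cdot)<l-\varepsilon\}\mid B_{(\rho/2)^{1+2s}}(x)\times B_{\rho/2}(v)\big)\le C\varepsilon^{-2}a.\tag{4.4}$$

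*Proof.* Use the coordinates

$$(t',x',v')\mapsto(t+\rho^{2s}t',\ x+\rho^{1+2s}x'+\rho^{2s}t'v,\ v+\rho v').$$

The new kernel is $\rho^{d+2s}K(v+\rho\,\cdot,v+\rho\,\cdot)$. By (2.4), the new operator is uniformly admissible on $B_2$. Both sides of (4.1) scale in the same way, so (4.1) holds with $B_1$ in place of $B_{2R}$ on the transformed set $G$.

Apply Lemma 6 with $\psi=l\psi_0$, where $\psi_0\in C_c^\infty(\mathcal C_1)$ is a fixed cutoff equal to $1$ on $\mathcal C_{1/2}$. On $\{g<l-\varepsilon\}\cap\mathcal C_{1/2}$ we have $U>\varepsilon^2$. Thus (3.1) gives (4.4).

Let $U_\eta$ be the mollification of $U$ in $v$ at scale $\eta\le1/2$. By coercivity and (3.1),

$$\int_G\|U-U_\eta\|^2_{L^2(B_{1/2})}dy\le C\eta^{2s}a.$$

Choose $p>2$ with $H^\alpha(\mathbb R^{1+d})\subset L^p$. By (3.2), $\|U_\eta(\cdot,v')\|_{L^p}\le C\eta^{-d-q}a^{1/2}$ for every $v'$. Chebyshev's inequality gives

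$$|\{U>\varepsilon^2\}\cap\mathcal C_{1/2}\cap(G\times\mathbb R^d)|\le C\varepsilon^{-2p}\big(\eta^{2s}a+\eta^{-p(d+q)}a^{p/2}\big).$$

The case $a=0$ is trivial. Otherwise take $\eta=a^\theta/2$ with $\theta>0$ small, so that the bracket is at most $Ca^{1+\beta}$. The points lying over $G^c$ contribute at most the first term of (4.3). ∎

We also need to pass from balls to tubes. For $\rho\le1$ and $r=(R+2)\rho^{2s}$,

$$\int_{B_R}\operatorname{dens}(G^c\mid Z_\rho(y,v))\,dv\le C\operatorname{dens}(G^c\mid\mathbb B_r(y))^{1/(d+1)}.\tag{4.5}$$

Indeed, the times $|t'-t|<\varepsilon\rho^{2s}$ contribute at most $C\varepsilon$. Any other point lies in $Z_\rho(y,v)$ only for $v$ in a ball of radius $\rho/\varepsilon$. Since $|Z_\rho|=c\rho^d|\mathbb B_r|$, those points contribute at most $C\varepsilon^{-d}\operatorname{dens}(G^c\mid\mathbb B_r(y))$. Optimizing in $\varepsilon$ gives (4.5).

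### Step 3. A base point

Put $\rho_k=2^{-k}$, $\sigma_k=\rho_k^{1+2s}$ and $r_k=(R+2)\rho_k^{2s}$. We claim there are $\alpha_1=\alpha_1(d,s)>0$ and $y_0\in Y$ such that

$$\operatorname{dens}(G^c\mid\mathbb B_r(y_0))\le Cr^\alpha\qquad(0<r\le r_0),\tag{4.6}$$

$$\int_{E_{y_0}}\operatorname{dens}(\{g<\tfrac12\}\mid\mathcal C_{\rho_k}(y_0,v))\,dv\le C\rho_k^{\alpha_1}\qquad(k\ge k_*).\tag{4.7}$$

Here $k_*$ is the least integer with $(R+2)\rho_{k_*}^{2s}\le r_0$. The notation $r_k$ is used only for $k\ge k_*\ge1$.

By (4.2),

$$|\{y\in Y:y+h\notin G\}|\le C|h|^{2\alpha}\qquad(|h|\le r_0).\tag{4.8}$$

Averaging in $h$ gives

$$\int_Y\operatorname{dens}(G^c\mid\mathbb B_r(y))\,dy\le Cr^{2\alpha}.\tag{4.9}$$

Now apply Lemma 6 with a fixed $\psi$ equal to $1$ on $\mathbb B_{2r_0}\times B_{3R}$. Fix $\rho\le\rho_{k_*}$ and $(t',x',v')\in\mathcal C_\rho(0,0)$. Put $h(v)=(t',x'+t'v)$. The map $(y,v)\mapsto(y+h(v),v+v')$ preserves measure. We estimate the measure of

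$$\{(y,v):y\in Y,\ v\in E_y,\ g(y+h(v),v+v')<\tfrac12\}.$$

By (4.8), the part where $y+h(v)\notin G$ has measure at most $C\rho^{4s\alpha}$. On the rest, both $y$ and $y+h(v)$ lie in $G$, while $U(y,v)=0$ and $U(y+h(v),v+v')>1/4$.

For $\eta\le1$, (4.1) and (3.1) give $\int_G\|U-U_\eta\|^2_{L^2(B_{R+1})}dy\le C\eta^{2s}$. By (3.2) and $|\nabla_vU_\eta|\le C/\eta$,

$$\int_{B_R}\int_Y|U_\eta(y+h(v),v+v')-U_\eta(y,v)|^2dy\,dv\le C\eta^{-2d-2q}\rho^{4s\alpha}.$$

So the measure in question is at most $C(\eta^{2s}+\eta^{-2d-2q}\rho^{4s\alpha})$. Take $\eta$ to be a small power of $\rho$, and average over $(t',x',v')$. For some $\alpha_1>0$ we get

$$\int_Y\int_{E_y}\operatorname{dens}(\{g<\tfrac12\}\mid\mathcal C_\rho(y,v))\,dv\,dy\le C\rho^{2\alpha_1}.\tag{4.10}$$

Multiply (4.9) by $r^{-\alpha}$ and sum over $r=2^{-j}r_0$. Multiply (4.10) by $\rho^{-\alpha_1}$ and sum over $\rho=\rho_k$. The total is the integral over $Y$ of a nonnegative function, and it is at most $C$. Since $|Y|\ge c$, that function is at most $C$ at some $y_0\in Y$. This proves (4.6) and (4.7).

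### Step 4. Induction on scales

Put

$$\nu=\tfrac13\min\Big\{\alpha_1,\frac{2s\alpha}{d+1}\Big\},\qquad\nu'=\frac{\nu\beta}{4p}.$$

Let $k_0>k_*$ be large. In this step $c$ and $C$ do not depend on $k_0$ or $k$, and $k_0$ is chosen in terms of them.

Take $\varepsilon_0=c\,\sigma_{k_0}$ with $c$ so small that

$$\mathcal C_{\rho_{k_0}}(y,v)\subset\mathcal C_{2\rho_{k_0}}(y_0,v)\quad\text{for }|y-y_0|<2\varepsilon_0,\ v\in B_R.\tag{4.11}$$

For $k\ge k_0$ define

$$d_k=\varepsilon_0+\min\Big\{\varepsilon_0,\sum_{j\ge k}r_j\Big\},\qquad N_k=\mathbb B_{d_k}(y_0),\qquad l_k=\frac12-\sum_{k_0\le j<k}\rho_j^{\nu'}.$$

The balls $N_k$ decrease and contain $\mathbb B_{\varepsilon_0}(y_0)$. For $k_0$ large, $l_k\ge3/8$, $\sum_{j\ge k_0}\rho_j^\nu\le\mu_1/4$, and all balls and tubes used below lie in $\mathbb B_{r_0}(y_0)$.

We prove the following statement by induction.

> **P(k).** For every $y\in N_k$ there is a measurable set $V_k(y)\subset B_R$ with $|V_k(y)|\ge\mu_1/2-\sum_{k_0\le j<k}\rho_j^\nu$, such that
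> $$\operatorname{dens}(\{g<l_k\}\mid\mathcal C_{\rho_k}(y,v))\le\rho_k^\nu\quad\text{for all }v\in V_k(y).$$

*Base case.* Apply Chebyshev's inequality to (4.7) with $k=k_0-1$, and use (4.11). This gives a set of velocities of measure at least $\mu_1/2$ on which the density is at most $C\rho_{k_0}^{\alpha_1}\le\rho_{k_0}^\nu$. So P($k_0$) holds.

Now assume P($k$).

*(i) The density is bounded below on average at scale $\sigma_{k+1}$.* Let $y=(t,x)\in N_k$ and $v\in V_k(y)$. By (4.4) with $\varepsilon=1/8$, we have $g(t,\cdot,\cdot)\ge1/4$ on at least half of $B_{\sigma_{k+1}}(x)\times B_{\rho_{k+1}}(v)$. So the mean of $\Phi(g)$ over this set is at least $1/8$. Integrate over $v\in V_k(y)$, a set of measure at least $\mu_1/4$. We obtain

$$\frac1{|B_{\sigma_{k+1}}|}\int_{B_{\sigma_{k+1}}}m(t,x+\xi)\,d\xi\ge\frac{\mu_1}{32}=2m_0\qquad\text{for all }(t,x)\in N_k.\tag{4.12}$$

*(ii) The non-elliptic set is sparse at scale $r_k$.* We claim that

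$$\operatorname{dens}(G^c\mid\mathbb B_{r_k}(y))\le C\rho_k^{2s\alpha}\qquad\text{for all }y\in N_{k+1}.\tag{4.13}$$

If $\sum_{j\ge k}r_j>\varepsilon_0$, then $r_k\ge c\varepsilon_0$. Hence $\mathbb B_{r_k}(y)\subset\mathbb B_{Cr_k}(y_0)$, and (4.6) gives the claim.

Otherwise $d_k=d_{k+1}+r_k$, so $\mathbb B_{r_k}(y)\subset N_k$. At each point of $G^c$ in this ball, $m$ differs from its average (4.12) by at least $m_0$. By Jensen's inequality and (4.2), such points have density at most $C(\sigma_{k+1}/r_k)^{2\alpha}\le C\rho_k^{2\alpha}$. This proves (4.13).

*(iii) Most tubes are mostly elliptic.* Let $y\in N_{k+1}$. By (4.13) and (4.5),

$$\int_{B_R}\operatorname{dens}(G^c\mid Z_{\rho_{k+1}}(y,v))\,dv\le C\rho_k^{3\nu}.$$

Define $V_{k+1}(y)$ by removing from $V_k(y)$ the velocities at which the integrand exceeds $\frac12\rho_{k+1}^\nu$. The removed set has measure at most $C\rho_k^{2\nu}\le\rho_k^\nu$.

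For $v\in V_{k+1}(y)$, (4.3) with $\varepsilon=\rho_k^{\nu'}$ gives

$$\operatorname{dens}(\{g<l_{k+1}\}\mid\mathcal C_{\rho_{k+1}}(y,v))\le\tfrac12\rho_{k+1}^\nu+C\rho_k^{\nu+\nu\beta/2}\le\rho_{k+1}^\nu.$$

This proves P($k+1$). We now fix $k_0$, and with it $\varepsilon_0$.

### Step 5. The pointwise bound

Let $k\to\infty$ in (4.12). Since $m$ is continuous, $\mathbb B_{\varepsilon_0}(y_0)\subset G$.

Take $k_1\ge k_0$ with $r_{k_1}\le\varepsilon_0$. Put $\rho=\rho_{k_1}$ and pick $v_0\in V_{k_1}(y_0)$. For a small $c=c(s)$, every $(y,v)\in\mathcal C_{c\rho}(y_0,v_0)$ satisfies

$$\mathcal C_{c\rho}(y,v)\subset\mathcal C_\rho(y_0,v_0)\subset G\times\mathbb R^d.$$

For such $(y,v)$ put

$$a_j=\operatorname{dens}\big(\{g<\tfrac14+2^{-j-3}\}\mid\mathcal C_{2^{-j}c\rho}(y,v)\big).$$

By P($k_1$), $a_0\le C\rho^\nu$. By (4.3), $a_{j+1}\le C4^{pj}a_j^{1+\beta}$. If $k_1$ is large enough, depending only on the constants, then $a_j\to0$. By continuity, $g(y,v)\ge1/4$.

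Thus $f\ge\ell/4$ on $\mathcal C_{c\rho}(y_0,v_0)$. This set contains a product of balls of controlled radius, which proves Theorem 4. ∎

## 5. Proof of Theorem 2

We follow Briant's scheme. The interior barriers are adapted from [IMS, HST].

### 5.1 Comparison and gain

In the next lemma, $U$ and $S$ are as in §2.2 with $g=f$.

**Lemma 8.** *Let $\psi$ be as in §2.2 on $[t_1,t_2]\times\overline\Omega\times\mathbb R^d$. Suppose that $\psi\le f$ at $t=t_1$, that $\mathcal T\psi-L\psi\le S$ wherever $f<\psi$, and that $\int U\,v\cdot n\,dv\ge0$ on $\partial\Omega$. Then $\psi\le f$ on $[t_1,t_2]$.*

*Proof.* Integrating (2.6) in $v$ gives $\partial_t\int U\,dv+\operatorname{div}_x\int Uv\,dv\le0$. The field $\int Uv\,dv$ is continuous up to $\partial\Omega$, because $U$ is bounded with bounded velocity support and grazing velocities form a null set. Integrate over inner $C^1$ approximations of $\Omega$ and pass to the limit. Then $\iint U$ is nonincreasing in time, and it vanishes at $t_1$. ∎

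Suppose that at some $y$ we have $f\ge\delta$ on a set $\mathcal A$, and $\psi\le\delta/2$ for all velocities. By (2.2), $S(v)\ge c\delta^2\mathcal G(\mathcal A,v)$, where

$$\mathcal G(\mathcal A,v)=\int_{\mathcal A}|v'-v|^{-d-2s}\int_{w\perp v'-v}\mathbf 1_{\mathcal A}(v+w)|w|^{\gamma+2s+1}dw\,dv'.$$

**Lemma 9.** *(a) If $0<\xi\le1/4$ and $|v-v_0|\le\sqrt2(1-\xi)R$, then $\mathcal G(B_R(v_0),v)\ge c\,\xi^{2d-1}R^{d+\gamma}$.*

*(b) For a unit vector $e$ let $\mathcal A_e=\{w:w\cdot e\ge1,\ |w|\le10\}$. Then $\mathcal G(\mathcal A_e,v)\ge c$ for $|v|\le2$.*

*Proof.* Suppose $w_+-v$ and $w_--v$ are orthogonal and of length $r$, and that $\mathcal A$ contains both balls $B_{\xi r}(w_\pm)$. For $v'\in B_{\xi r/4}(w_+)$, the hyperplane $v+(v'-v)^\perp$ passes within $\xi r/2$ of $w_-$. It therefore cuts $B_{\xi r}(w_-)$ in a disc of radius at least $\xi r/2$, on which $|w|\approx r$. Hence $\mathcal G(\mathcal A,v)\ge c\,\xi^{2d-1}r^{d+\gamma}$.

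For (a), reduce to $v_0=0$, $R=1$ and $v=|v|e_1$. Take $w_\pm=v+\max\{|v|/2,1/4\}(-e_1\pm e_2)$. Then $|w_\pm|\le1-\xi$ and $1/3\le r\le1$.

For (b), take $\xi=1/8$ and $w_\pm=v+4(e\pm e')$, where $e'\perp e$ is a unit vector. ∎

### 5.2 The initial ball

We may assume $\tau\le1$. The hypotheses are invariant under time translation. So it suffices to prove the bound at time $\tau$, uniformly over the class of all solutions satisfying the hypotheses on $(0,\tau]$ with the given constants.

By (G), we can choose $R\ge2$ and $\ell^*$ large, and then $\ell$ small, so that at each time each of the sets

$$\{|v|\ge R\},\qquad\{f>\ell^*\},\qquad\{|v|<R,\ f<\ell\}$$

carries mass at most $M_0/4$. Hence $|\{f(t)\ge\ell\}\cap(\Omega\times B_R)|\ge M_0/(4\ell^*)$. At least half of this lower bound remains if $\Omega$ is replaced by a suitable fixed compact set $\Omega'\subset\Omega$.

Cover $[\tau/8,\tau/4]\times\Omega'$ by finitely many small balls whose fourfold dilates lie in $(0,\tau/2)\times\Omega$. For each solution, Theorem 4 applies in one of them with a fixed $\mu$. The resulting product of balls contains one from a fixed finite list of smaller ones.

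The class thus splits into finitely many subclasses. In each, $f\ge\ell/4$ on a common neighbourhood of a common point $(t_1,x_1,v_1)$, with $t_1<\tau/2$ and $x_1\in\Omega$. Fix one subclass $\mathcal F$.

Call a point of $(0,\tau]\times\overline\Omega\times\mathbb R^d$ *filled* if it has a neighbourhood on which, within $(0,\tau]\times\Omega\times\mathbb R^d$, all $f\in\mathcal F$ are bounded below by one positive constant. On a compact set of filled points, the lower bound is uniform over $\mathcal F$.

### 5.3 Collisions fill all velocities

Let $(t_0,x_0,v_0)$ be filled, with $x_0\in\Omega$. Say $f\ge\delta$ for $|t-t_0|\le\varepsilon$, $t\le\tau$, $x\in B_\varepsilon(x_0)\subset\Omega$ and $v\in B_r(v_0)$, where $\varepsilon<t_0$.

Take a cutoff $\varphi(x,v)$ supported in $B_\varepsilon(x_0)\times B_{5r/4}(v_0)$ and equal to $1$ on $B_{\varepsilon/2}(x_0)\times B_{6r/5}(v_0)$. Put $\psi=\theta(t-t_0+\varepsilon)\varphi$. For $\theta$ small, $\psi\le\delta/2$, and Lemma 9(a) with $\xi=1/10$ gives

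$$\mathcal T\psi-L\psi\le C\theta\le S\quad\text{where }f<\psi.$$

By Lemma 8, $f\ge\psi$. So the velocity radius grows from $r$ to $6r/5$, on a smaller neighbourhood of $(t_0,x_0)$. Iterating, $(t_0,x_0,v)$ is filled for every $v$.

Let $P\subset(0,\tau]\times\Omega$ be the set of $(t,x)$ at which some velocity, and hence every velocity, is filled. It is relatively open and contains $(t_1,x_1)$.

### 5.4 Fast particles fill the domain

**Lemma 10.** *Given $M\ge1$ and $\varepsilon\in(0,1]$, there is $h_0>0$ with the following property. Let $0<h\le h_0$, $h<t_0\le\tau$, $x_0\in\overline\Omega$ and $|v_0|\le M$. Suppose that*

* *$\{t_0-h\}\times\overline B_{2\varepsilon h}(x_0-hv_0)\subset P$;*
* *$v\cdot n(x)>0$ whenever $x\in\partial\Omega$, $|x-x_0|\le(M+2)h$ and $|v-v_0|\le\varepsilon$.*

*Then $(t_0,x_0,v_0)$ is filled.*

*Proof.* Take $\varphi\in C_c^\infty(B_1\times B_1)$ with $0\le\varphi\le1=\varphi(0,0)$. For $t_0-h\le t\le\min\{t_0+h,\tau\}$ put

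$$\psi=\delta\Big[\varphi\Big(\frac{x-x_0-(t-t_0)v}{\varepsilon h},\frac{v-v_0}\varepsilon\Big)-C_1(t-t_0+h)\Big].$$

On the torus, take $h_0$ small enough that the first term is supported in a chart.

The $v$-derivatives of $\psi/\delta$ are bounded independently of $h$. So we can choose $C_1=C_1(M,\varepsilon,\Lambda)$ such that $\mathcal T\psi=-\delta C_1\le L\psi$ for $|v|\le M+1$.

By the first hypothesis and compactness, $\psi\le f$ at time $t_0-h$, for some $\delta>0$ independent of $f$. By the second, $U$ vanishes at incoming boundary velocities. Lemma 8 gives $f\ge\psi$. Finally, $\psi(t_0,x_0,v_0)\ge\delta/2$ if $h\le1/(2C_1)$. ∎

Let $t_*\in(t_1,\tau]$ and $x_*\in\Omega$. Join $x_1$ to $x_*$ by a Lipschitz path $X:[t_1,t_*]\to\Omega$, and let $M-1$ bound its speed. Divide $[t_1,t_*]$ into equal steps of length $h$, so small that $\{t_1\}\times\overline B_h(x_1)\subset P$ and the path stays more than $(M+3)h$ from $\partial\Omega$.

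Apply Lemma 10 with $\varepsilon=1/2$ and $v_0=(x_0-X(t))/h$, for each $x_0\in\overline B_h(X(t+h))$. For $h\le h_0$ it gives

$$\{t\}\times\overline B_h(X(t))\subset P\ \Longrightarrow\ \{t+h\}\times\overline B_h(X(t+h))\subset P.$$

Hence $P\supset(t_1,\tau]\times\Omega$.

Next let $t_0>t_1$, $x_0\in\partial\Omega$ and $v_0\cdot n(x_0)>0$. Take $\varepsilon=\min\{1,v_0\cdot n(x_0)/4\}$. Since $\partial\Omega$ is $C^1$, both hypotheses of Lemma 10 hold for small $h$. So every strictly outgoing boundary point with $t_0>t_1$ is filled.

### 5.5 A radial lower bound up to the boundary

At each point of $[\tau/2,\tau]\times\overline\Omega$, all velocities in some set $\mathcal A_e$ are filled. Take $e=n(x)$ at boundary points and any $e$ at interior points. By compactness and Lemma 9(b), there are $\delta,c_1\in(0,1]$ such that, for all $f\in\mathcal F$ and $t\in[\tau/2,\tau]$:

* $S\ge c_1$ on $\Omega\times B_2$ whenever $\psi\le\delta/2$;
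* $J\ge c_1$ on $\partial\Omega$.

Consider a barrier satisfying

$$\psi=\psi(t,|v|)\le c_1b_0e^{-|v|^2/b_0}.\tag{5.1}$$

For incoming $v$, (BC) gives $(\psi-f)(v)\le(1-\iota)(\psi-f)(\mathcal Rv)$, so $U(v)\le U(\mathcal Rv)$. The map $\mathcal R$ exchanges incoming and outgoing velocities and preserves $|v\cdot n|\,dv$. Therefore the boundary hypothesis of Lemma 8 holds.

Take $\psi=\theta(t-\tau/2)\varphi(v)$, where $\varphi$ is a radial cutoff supported in $B_2$ and equal to $1$ on $B_1$. For small $\theta$, Lemma 8 applies. It gives $a_0>0$ with

$$f\ge a_0\quad\text{on }[3\tau/4,\tau]\times\Omega\times B_1.$$

Decrease $a_0$ so that $a_0\le\min\{1/2,\ c_1b_0e^{-1/b_0}\}$.

### 5.6 The Gaussian tail

This is the iteration of [PW, M, IMS]. Put

$$\tau_k=\tau(1-2^{-k-2}),\qquad\xi_k=2^{-k-3},\qquad R_0=1,\qquad R_{k+1}=\sqrt2(1-2\xi_k)R_k.$$

The radii increase, and $c\,2^{k/2}\le R_k\le2^{k/2}$. For a small $\theta\in(0,1)$ define

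$$a_{k+1}=\theta^{k+1}(\tau_{k+1}-\tau_k)a_k^2.$$

Then $a_k\le a_0^{2^k}$. We show by induction that $f\ge a_k$ on $[\tau_k,\tau]\times\Omega\times B_{R_k}$.

Let $\varphi_k$ be a radial cutoff equal to $1$ on $B_{R_{k+1}}$, supported in $B_{\sqrt2(1-\xi_k)R_k}$, with $\|\varphi_k\|_{C^2}\le C\xi_k^{-2}$. Put $\psi=\theta^{k+1}a_k^2(t-\tau_k)\varphi_k$.

We have $\psi\le a_k^2\le a_k/2$. Also $\psi\le a_0^{2^{k+1}}$, and $|v|^2\le2^{k+1}$ on its support, so (5.1) holds. Where $f<\psi$, (2.4) and Lemma 9(a) give

$$\mathcal T\psi-L\psi\le(C\theta)^{k+1}a_k^2,\qquad S\ge C^{-k-1}a_k^2,$$

with $C>1$ independent of $k$ and $\theta$. Take $\theta=C^{-2}$. Lemma 8 completes the induction.

The sequence $2^{-k}\log(1/a_k)$ has increments at most $C(k+1)2^{-k}$, so it is bounded. Hence $a_k\ge e^{-C2^k}$. If $R_{k-1}\le|v|<R_k$, then $2^k\le C|v|^2$. It follows that $f(\tau,x,v)\ge ce^{-C|v|^2}$ for all $x$ and $v$. Taking the worst constants over the finitely many subclasses proves Theorem 2. ∎

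## 6. Proofs of Theorem 1 and Corollary 3

**Proof of Theorem 1.** The bound on the densities gives (H). The conservation laws, the H-theorem and the inequality

$$f\log_+f\le f\log f+|v|^2f+e^{-|v|^2}$$

give (G), with constants depending on $\Lambda,M_0,H_0$. Theorem 2 yields the lower bound in (a). In particular $f\ge c$ on $[\tau/2,T)\times\mathbb T^d\times B_2$.

For the upper bound we use the argument of [Si]. As in [HST], the pointwise lower bound replaces the entropy hypothesis.

Let $N(t)=\max_{x,v}f(t)$. This function is locally Lipschitz. At almost every $t\ge\tau/2$ we have $N'=Lf+\lambda N$, evaluated at a maximum point $(x,v)$.

Consider the cone $\Sigma=\{v+z:|v\cdot z|\le|z|\}$. It satisfies $|\Sigma\cap B_r(v)|\ge cr^d/\langle v\rangle$. For $v+z\in\Sigma$ with $z\ne0$, the hyperplane $v+z^\perp$ passes within distance $1$ of the origin. It therefore meets $B_2$ in a disc of radius at least $\sqrt3$. By (2.2),

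$$K(v,v+z)\ge c\langle v\rangle^{\gamma+2s+1}|z|^{-d-2s}.$$

On $\Sigma$ we also have $|v+z|^2\ge|v|^2-1$. The mass and energy bound then gives

$$|\Sigma\cap\{f\ge N/2\}|\le\frac{C}{N\langle v\rangle^2}.$$

Choose $r^d=C'/(N\langle v\rangle)$ with $C'$ large, so that $f<N/2$ on at least half of $\Sigma\cap B_r(v)$. Then

$$-Lf(v)\ge cN\langle v\rangle^{\gamma+2s}r^{-2s}\ge c\langle v\rangle^{\gamma+2s}N^{1+2s/d}.$$

If $\gamma\ge0$, then $\lambda\le C\langle v\rangle^\gamma$. If $\gamma<0$, splitting the convolution at radius $N^{-1/d}$ gives $\lambda\le CN^{|\gamma|/d}$, and $|\gamma|<2s$. In both cases,

$$N'\le-cN^{1+2s/d}\quad\text{whenever }N\ge N_0,$$

for a controlled constant $N_0$. Hence $N(t)\le N_0+C(t-\tau/2)^{-d/(2s)}$. This proves (a).

By (a) with $\tau/2$ in place of $\tau$, (1.1) holds on $[\tau/2,T)$ with constants independent of $T$. Theorem 1.2 of [IS1] states that, under (1.1) and for $0\le\gamma+2s\le2$, all weighted derivatives of a smooth, periodic, rapidly decaying solution are bounded after any positive time, independently of $T$. For $\gamma\le0$ the bounds also depend on the polynomial decay constants at the starting time. Applying it from time $\tau/2$ gives (b).

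Corollary 1.5 of [IS1], which rests on [DV, Theorem 2], states that such a global solution satisfying (1.1) converges to $\mathcal M$ faster than any power of $t$. Interpolation with (b) gives (c). ∎

**Proof of Corollary 3.** Suppose the second alternative fails. Then the densities are uniformly bounded on intervals $[t_j,t_j+\delta]$ with $t_j\to\infty$.

The translates $f(t_j+\cdot)$ have the same mass, and entropy at most that of $f(0)$. By Theorem 1(a) and (b), a subsequence converges on $[\delta/2,\delta)$, with all weighted derivatives, to a solution $f_\infty$ bounded below by a Gaussian.

The entropy of $f$ is nonincreasing and bounded below, so the entropy of $f_\infty$ is constant. Thus $f_\infty$ is a local Maxwellian with $\mathcal Tf_\infty=0$. Writing $\log f_\infty=A+B\cdot v+E|v|^2$, we get

$$\nabla E=0,\qquad\partial_tE\,I+\nabla^{\rm sym}B=0,\qquad\partial_tB+\nabla A=0,\qquad\partial_tA=0.$$

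Periodicity forces $A$, $B$ and $E$ to be constant. By the conservation laws, $f_\infty=\mathcal M$. So the entropy of $f(t)$ decreases to that of $\mathcal M$, and the Csiszár–Kullback inequality gives convergence in $L^1$. ∎

## References

[ADVW] R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, *Entropy dissipation and long-range interactions*, Arch. Ration. Mech. Anal. 152 (2000).

[B1] M. Briant, *Instantaneous filling of the vacuum for the full Boltzmann equation in convex domains*, arXiv:1302.1755.

[B2] M. Briant, *Instantaneous exponential lower bound for solutions to the Boltzmann equation with Maxwellian diffusion boundary conditions*, Kinet. Relat. Models 8 (2015).

[CS] J. Chaker, L. Silvestre, *Coercivity estimates for integro-differential operators*, arXiv:1904.13014.

[DLM] R. DiPerna, P.-L. Lions, Y. Meyer, *$L^p$ regularity of velocity averages*, Ann. Inst. H. Poincaré Anal. Non Linéaire 8 (1991).

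[DV] L. Desvillettes, C. Villani, *On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation*, Invent. Math. 159 (2005).

[FRW] X. Fernández-Real, X. Ros-Oton, M. Weidner, *Regularity for the Boltzmann equation conditional to pressure and moment bounds*, preprint.

[GIMV] F. Golse, C. Imbert, C. Mouhot, A. Vasseur, *Harnack inequality for kinetic Fokker–Planck equations with rough coefficients and application to the Landau equation*, Ann. Sc. Norm. Super. Pisa 19 (2019).

[GLPS] F. Golse, P.-L. Lions, B. Perthame, R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988).

[HJKLP] L. He, J.-C. Jiang, J.-I. Kim, D. Lee, S. Park, *A kinetic concentration criterion for large-data Boltzmann dynamics*, arXiv:2610.12093.

[HST] C. Henderson, S. Snelson, A. Tarfulea, *Self-generating lower bounds and continuation for the Boltzmann equation*, arXiv:2005.13668.

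[IMS] C. Imbert, C. Mouhot, L. Silvestre, *Gaussian lower bounds for the Boltzmann equation without cut-off*, arXiv:1903.11278.

[IS1] C. Imbert, L. Silvestre, *Global regularity estimates for the Boltzmann equation without cut-off*, J. Amer. Math. Soc. 35 (2022); arXiv:1909.12729.

[IS2] C. Imbert, L. Silvestre, *The weak Harnack inequality for the Boltzmann equation without cut-off*, J. Eur. Math. Soc. 22 (2020).

[M] C. Mouhot, *Quantitative lower bounds for the full Boltzmann equation. I. Periodic boundary conditions*, Comm. Partial Differential Equations 30 (2005).

[PW] A. Pulvirenti, B. Wennberg, *A Maxwellian lower bound for solutions to the Boltzmann equation*, Comm. Math. Phys. 183 (1997).

[Si] L. Silvestre, *A new regularization mechanism for the Boltzmann equation without cut-off*, Comm. Math. Phys. 348 (2016).

[Su] J.-K. Su, *Quantitative lower bound for solutions to the Boltzmann equation in non-convex domains*, arXiv:2505.03396.
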